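\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\ES}{ES}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\alph{enumi})}

\begin{document}

\title[Near neighbor search under symmetric norms]{Near neighbor search under symmetric norms with approximation $O(\log\log d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

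\begin{abstract}
We study approximate near neighbor search among $n$ points of $\R^d$ under an arbitrary symmetric norm. For every fixed $\varepsilon>0$ we construct a data structure with approximation factor $O(\log\log d)$, space and preprocessing time $n^{1+\varepsilon}(d\log n)^{O(1)}$ and query time $n^{\varepsilon}(d\log n)^{O(1)}$. This is the factor which Indyk obtained for the maximum norm. The previous bound for general symmetric norms was larger by a factor of order $(\log\log n)^2$. Moreover, $d$ can be replaced in the approximation factor by the dimension of the largest cube which disjointly supported vectors span up to distortion $4$. We write the norm as an infimum over profiles and interchange this infimum with the minimum over the data. The inner problem is solved by a random tree, which is analyzed with the infimum representation of Expected Shortfall. For the outer problem $4d^2$ profiles suffice. As an application, we obtain a single data structure which serves all symmetric norms at once.
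\end{abstract}
\maketitle

\noindent{\small\textsc{Key words:} Near Neighbor Search; Symmetric Norm; Spectral Risk Measure

\noindent\textsc{AMS subject classifications:} 68P05, 68W25, 46B45}

\section{Introduction}

In near neighbor search, a set of $n$ points in $\R^d$ is preprocessed so that a point close to a given query can be found without inspecting the whole set. In high dimension one accepts an answer whose distance exceeds the target radius by some factor. The question is how small this factor can be if the space is nearly linear in $n$ and the query time is a small power of $n$. The answer depends on the norm. We consider \emph{symmetric} norms, which are invariant under permutations and sign changes of the coordinates. They include the $\ell_p$, Orlicz and Lorentz norms and the norms induced by spectral risk measures.

One part of the literature treats particular norms. For $\ell_1$ and $\ell_2$, a constant factor is achieved by locality-sensitive hashing, see \citet{IM98}. For $\ell_\infty$, \citet{Indyk01} obtained the factor $O(\log\log d)$ with a decision tree. His trade-off between space and approximation is optimal for deterministic decision trees by \citet{ACP08}, and \citet{KP12} gave related lower bounds for randomized data structures with few probes. For $\ell_p$, the factor $O(\log p)$ is due to \citet{AS25}.

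Another part treats whole classes of norms. For arbitrary norms, \citet{ANNRW18} achieve the factor $O(\log d)$ in the cell-probe model. The work closest to ours is \citet{ANNRW17}. There, the factor $O(\log\log d)$ is shown for Orlicz norms and for top-$k$ norms, and a general symmetric norm is embedded into an $\ell_\infty$-product of $\ell_1$-products of top-$k$ norms. Each product costs a further factor of order $\log\log n$, which gives $O((\log\log n)^2\log\log d)$ altogether. To our knowledge this is still the best bound, and it has remained open whether every symmetric norm admits the factor $O(\log\log d)$ of the maximum norm.

We show that it does (Theorem \ref{thm:main}). In fact, we obtain the factor $O(\log\log(4\mu))$, where $\mu\le d$ is the largest dimension of an $\ell_\infty$-space spanned with distortion less than $4$ by vectors with disjoint supports. This contains the bound $O(\log p)$ for $\ell_p$. It cannot be improved in order for any family of symmetric norms without improving Indyk's bound for $\ell_\infty^\mu$.

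The plan of the proof comes from risk-sensitive control. \citet{BG20} minimize a spectral risk measure over the policies of a Markov Decision Process. They write the risk measure as an infimum over auxiliary functions, following \citet{RU00} and \citet{Pichler15}, and interchange the two infima. The inner problem then becomes tractable, and the outer one is restricted to piecewise linear functions. We proceed in the same way, with data points in the place of policies. A symmetric norm is an infimum over \emph{profiles}, and for a fixed profile closeness is expressed by stop-loss sums which are additive over the coordinates. No embedding into a product is needed, and the losses of the individual steps add up instead of multiplying.

Several ingredients of the inner problem are borrowed. Overlapping cuts, doubly exponential tails and the removal of dense balls go back to \citet{Indyk01}, and cuts by the distance from a center were used for product metrics in \citet{Indyk02}. Random coordinate cuts appear in \citet{IM98}, inductive bounds on the success probability of such trees in \citet{ARS17}, and centering at coordinatewise medians in \citet{KNT21}. What is new is the reduction to profiles and the proof that a point set without a useful cut is concentrated in a ball of radius $O(\log\log(4\mu))$.

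Section \ref{sec:norms} collects the facts on symmetric norms which we need. In Section \ref{sec:model} we state the search problem and split it into an inner and an outer problem. The tree for the inner problem is constructed in Section \ref{sec:tree} and its approximation guarantee is proved in Section \ref{sec:guarantee}. Section \ref{sec:outer} treats the outer problem and contains the main theorem. In Section \ref{sec:universal} we apply the results to the situation where the norm is only revealed with the query.

\section{Symmetric Norms and Spectral Risk Measures}\label{sec:norms}

Throughout, $d\ge2$, $[d]=\{1,\dots,d\}$ and $\log$ is the logarithm to base $2$. The words increasing and decreasing are used in the weak sense. For $x\in\R^d$ we denote by $|x|$ the vector of absolute values and by $x^*$ the decreasing rearrangement of $|x|$. For $J\subseteq[d]$, the vector $x\one_J$ agrees with $x$ on $J$ and vanishes elsewhere.

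\begin{definition}
A norm $\|\cdot\|$ on $\R^d$ is \emph{symmetric} if $\|x\|=\|x^*\|$ for all $x$. For integers $k\ge0$ and reals $t\ge0$ we set
\[
T_k(x)=\sum_{i=1}^{\min\{k,d\}}x_i^*,\qquad S_x(t)=\sum_{i=1}^d(|x_i|-t)^+ .
\]
We write $x\preceq y$ if $T_k(x)\le T_k(y)$ for all $k\in[d]$. A \emph{profile} is a vector $y$ with $y_1\ge\dots\ge y_d>0$.
\end{definition}

For $k\ge1$ the \emph{top-$k$ norm} $T_k$ is a symmetric norm. It is additive on non-negative decreasing vectors. If $|x|$ is viewed as a random variable on $[d]$ with the uniform distribution, then $T_k(x)/k$ is its Expected Shortfall $\ES_{1-k/d}$ for $k\in[d]$. We will often use the dominance theorem of \citet{Fan51}: for every symmetric norm,
\begin{equation}\label{eq:fan}
x\preceq y\quad\Longrightarrow\quad\|x\|\le\|y\| .
\end{equation}
In particular, symmetric norms are increasing in each $|x_i|$. The following representations are classical. Part a) is the discrete form of the formula of \citet{RU00}.

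\begin{proposition}\label{prop:rep}
Let $x,y\in\R^d$.
\begin{enumerate}
\item For every integer $k\ge0$ we have $T_k(x)=\min_{t\ge0}\{kt+S_x(t)\}$. If $k\in[d]$, the minimum is attained at $t=x_k^*$.
\item $x\preceq y$ holds if and only if $S_x(t)\le S_y(t)$ for all $t\ge0$.
\item Every symmetric norm satisfies $\|x\|=\inf\{\|y\|: y\text{ is a profile and }x\preceq y\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Summing $x_i^*\le t+(x_i^*-t)^+$ gives $T_k(x)\le kt+S_x(t)$. Equality holds at $t=x_k^*$ for $k\in[d]$, at $t=x_1^*$ for $k=0$ and at $t=0$ for $k>d$. Part b) follows from a) and $S_x(t)=\max_{0\le k\le d}\{T_k(x)-kt\}$. For c), use \eqref{eq:fan} and the profiles $x^*+(\eta,\dots,\eta)$ with $\eta\downarrow0$.
\end{proof}

The approximation factor will depend on the norm only through the following quantity.

\begin{definition}
The \emph{cube dimension} $\mu$ of a symmetric norm is the largest number of vectors $v_1,\dots,v_\mu\in\R^d$ with pairwise disjoint supports such that
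\[
\|v_\ell\|>\tfrac14\|v_1+\dots+v_\mu\|,\qquad \ell=1,\dots,\mu .
\]
We write $m=4\mu$.
\end{definition}

Clearly $1\le\mu\le d$, and the maximum norm has $\mu=d$.

\begin{example}\label{ex:cube}
Let $v_1,\dots,v_\mu$ be as in the definition, scaled such that their sum $v$ has norm $1$.
\begin{enumerate}
\item For $\ell_p$ we get $1=\sum_\ell\|v_\ell\|^p>\mu4^{-p}$, so $\mu<4^p$.
\item Consider the Luxemburg norm of an Orlicz function $\psi$ with $\psi(2t)\le\Lambda\psi(t)$ for all $t\ge0$. From $\|v_\ell\|>1/4$ we get $\sum_i\psi(|v_{\ell,i}|)>\Lambda^{-2}$, whereas $\sum_i\psi(|v_i|)\le1$. Thus $\mu<\Lambda^2$.
\item Let $\phi:[0,1]\to\R_+$ be increasing with integral $1$ and let $\|x\|=\int_0^1F_{|x|}^{-1}(u)\phi(u)\,du$ be the spectral risk measure of $|x|$ in the sense of \citet{Acerbi02}. Then $\|x\|_1/d\le\|x\|\le\phi(1)\|x\|_1/d$. Hence $\mu/4<\sum_\ell\|v_\ell\|\le\phi(1)$. In particular, $\mu<4d/k$ for $T_k$.
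\end{enumerate}
\end{example}

The next lemma says that small parts of a vector have a small norm on average. Arguments of this type are familiar from the theory of Banach lattices without large cubes, see Section 1.f of \citet{LT79}. We include the proof since the dependence on $m$ matters.

\begin{lemma}\label{lem:parts}
Let $v\in\R^d$.
\begin{enumerate}
\item If $J_1,\dots,J_M\subseteq[d]$ are pairwise disjoint, possibly empty, and $M=m^h$ with an integer $h\ge1$, then $\frac1M\sum_{\ell=1}^M\|v\one_{J_\ell}\|\le2^{-h}\|v\|$.
\item If $h\ge2$ is an integer and $J\subseteq[d]$ is a random set with $\P(i\in J)\le m^{-2h}$ for all $i$, then $\E\|v\one_J\|\le2^{1-h}\|v\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $h=1$. Any sum of some of the vectors $v\one_{J_\ell}$ has norm at most $\|v\|$. So at most $\mu=m/4$ of them have norm larger than $\|v\|/4$, and the average is at most $\|v\|/4+\|v\|/4$. For $h>1$, form $m$ groups of $m^{h-1}$ sets. Apply the induction hypothesis within each group and the case $h=1$ to the unions of the groups.

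b) Let $\theta_h$ be the supremum of $\E\|v\one_J\|$ over all such random sets. Take $M=m^h$ independent copies $J_1,\dots,J_M$ of $J$, and let $J_\ell'$ consist of the elements of $J_\ell$ which lie in no other copy. These sets are disjoint. Moreover,
\[
\P(i\in J_\ell\setminus J_\ell')\le M m^{-4h}=m^{-3h}\le m^{-2(h+1)} .
\]
With part a) we obtain
\[
\E\|v\one_J\|\le\frac1M\sum_{\ell=1}^M\Big(\E\|v\one_{J_\ell'}\|+\E\|v\one_{J_\ell\setminus J_\ell'}\|\Big)\le2^{-h}\|v\|+\theta_{h+1}.
\]
So $\theta_h\le2^{-h}\|v\|+\theta_{h+1}$. Since $\theta_h\le dm^{-2h}\|v\|\to0$ as $h\to\infty$, the claim follows by summation.
\end{proof}

We can now pass from separate tail bounds for the top-$k$ norms to a bound for the given norm. A union bound over $k$ would introduce a dependence on $d$, which the following lemma avoids.

\begin{lemma}\label{lem:tails}
Let $w$ be a profile and $U$ a random vector in $\R^d$ with
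\[
\P\big(T_k(U)>h\,T_k(w)\big)\le m^{-2h}\qquad\text{for all }k\in[d]\text{ and all integers }h\ge2 .
\]
Then $\E\|U\|\le12\|w\|$.
\end{lemma}

\begin{proof}
Set $k_0=0$ and $k_1=1$. As long as possible, let $k_{s+1}$ be the least $k\in[d]$ with $T_k(w)\ge2T_{k_s}(w)$. Put $k_s'=k_{s+1}-1$, and $k_s'=d$ for the last index $s$. The sets $B_s=\{k_{s-1}+1,\dots,k_s\}$, $s\ge1$, are disjoint and
\[
T_{k_s'}(w)\le2T_{k_s}(w)\le4\big(T_{k_s}(w)-T_{k_{s-1}}(w)\big)=4\sum_{i\in B_s}w_i .
\]
Let $H_s$ be the least integer $h\ge2$ with $T_{k_s'}(U)\le h\,T_{k_s'}(w)$, and let $W=\sum_sH_s\,w\one_{B_s}$. Every $k\in[d]$ satisfies $k_s\le k\le k_s'$ for some $s$. Then $|B_s|\le k$ and therefore
\[
T_k(U)\le T_{k_s'}(U)\le4H_s\sum_{i\in B_s}w_i\le4T_k(W).
\]
By \eqref{eq:fan} we have $\|U\|\le4\|W\|$. For $h\ge2$ let $J_h$ be the union of the sets $B_s$ with $H_s>h$. By assumption, $\P(i\in J_h)\le m^{-2h}$ for all $i$. Since $0\le W\le2w+\sum_{h\ge2}w\one_{J_h}$ coordinatewise, Lemma \ref{lem:parts} b) yields
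\[
\E\|W\|\le\Big(2+\sum_{h\ge2}2^{1-h}\Big)\|w\|=3\|w\|. \qedhere
\]
\end{proof}

\section{Search Model}\label{sec:model}

Let $\|\cdot\|$ be a symmetric norm and let $P\subset\R^d$ be a set of $n\ge2$ data points.

\begin{definition}
A randomized data structure solves the \emph{near neighbor problem with factor $\kappa$} if the following holds for every fixed query $q\in\R^d$ with $\min_{p\in P}\|q-p\|\le1$. With probability at least $2/3$ it returns a point $p'\in P$ with $\|q-p'\|\le\kappa$.
\end{definition}

By rescaling the norm and the data, an arbitrary radius can be reduced to the radius $1$ with $\|e_1\|=1$, where $e_1$ is the first unit vector. The passage from a fixed radius to approximate nearest neighbors is standard, see \citet{HIM12}.

\begin{assumption}
Real arithmetic, including powers, comparisons and the drawing of a uniform number from $[0,1]$ take unit time. A real number takes unit space. The norm can be evaluated in time $d^{O(1)}$.
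\end{assumption}

Inserting Proposition \ref{prop:rep} c) and interchanging the infima, we obtain
\begin{align}
\min_{p\in P}\|q-p\|&=\min_{p\in P}\ \inf\big\{\|y\|: y\text{ profile},\ q-p\preceq y\big\}\notag\\
&=\inf\big\{\|y\|: y\text{ profile},\ q-p\preceq y\text{ for some }p\in P\big\}.\label{eq:outer}
\end{align}
For a fixed profile $y$, the \emph{inner problem} is this: given a query $q$ such that $q-p\preceq y$ for some $p\in P$, find a data point whose distance from $q$ is a small multiple of $\|y\|$. The minimization over $y$ in \eqref{eq:outer} is the \emph{outer problem}.

The advantage of the inner problem is that its promise has two forms, by Proposition \ref{prop:rep} b). The inequalities $T_k(q-p)\le T_k(y)$ allow cuts which never separate $q$ from $p$. The inequalities $S_{q-p}(t)\le S_y(t)$ are additive over the coordinates, and they bound the probability that a random coordinate cut separates $q$ from $p$.

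\section{Inner Problem: Construction of the Tree}\label{sec:tree}

In this section and the next we fix a profile $y$ and two parameters $\sigma>0$ and $\varepsilon\in(0,1]$, which control the space and the query time. The normalization $\|e_1\|=1$ is not needed here. We put $\gamma=1/(12d)$.

Every node of the tree belongs to a non-empty set $Q\subseteq P$, and the root belongs to $P$. Consider a node with $|Q|\ge2$. By a median of finitely many numbers we mean a value such that at most half of the numbers are larger and at most half are smaller. Let $z_i$ be a median of the numbers $p_i$, $p\in Q$, and call $z=(z_1,\dots,z_d)$ the \emph{center}. Let $b_k\ge0$ be a median of the numbers $T_k(p-z)$, $p\in Q$. The node has $2d$ \emph{coordinate tests} and $d$ \emph{radial tests}, namely the functions
\[
x\mapsto\pm(x_i-z_i),\quad i\in[d],\qquad\text{and}\qquad f_k(x)=T_k(x-z)-b_k,\quad k\in[d].
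\]
For a test $f$ and $a\ge0$, let $\tau_f(a)$ be the fraction of points $p\in Q$ with $f(p)>a$ if this fraction is at least $\gamma$, and let $\tau_f(a)=0$ otherwise. The function $\tau_f$ is decreasing, is bounded by $1/2$ and vanishes for large $a$.

\begin{definition}
A \emph{cut} $(f,a,t)$ consists of a test $f$, a position $a\ge0$ and a margin $t>0$. Its two children are
\[
Q^+=\{p\in Q:f(p)>a\},\qquad Q^-=\{p\in Q:f(p)\le a+2t\}.
\]
It sends a query $q$ to $Q^+$ if $f(q)>a+t$ and to $Q^-$ otherwise. It \emph{separates} $q$ from $p\in Q$ if the child to which $q$ is sent does not contain $p$. The cut is \emph{admissible} if
\[
\tau_f(a+2t)>0\qquad\text{and}\qquad\tau_f(a+2t)\ge\tau_f(a)^{1+\sigma}.
\]
\end{definition}

Every cut which is not admissible satisfies
\begin{equation}\label{eq:decay}
\tau_f(a+2t)\le\tau_f(a)^{1+\sigma}.
\end{equation}

\begin{lemma}\label{lem:cut}
\leavevmode
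\begin{enumerate}
\item Let $(f,a,t)$ be admissible and $\delta=\tau_f(a+2t)$. Then $\gamma\le\delta\le1/2$, both children are non-empty and have at most $(1-\delta)|Q|$ points, and
\[
|Q^+|^{1+\sigma}+|Q^-|^{1+\sigma}\le|Q|^{1+\sigma}.
\]
\item Fix $f$, $t$, $q$ and $p\in Q$. The set of positions $a$ at which $(f,a,t)$ separates $q$ from $p$ has Lebesgue measure at most $(|f(q)-f(p)|-t)^+$. It is empty if $|f(q)-f(p)|\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) We have $|Q^+|=\tau_f(a)|Q|$ and $|Q^-|=(1-\delta)|Q|$, where $\gamma\le\delta\le\tau_f(a)\le1/2$. Moreover, $\tau_f(a)^{1+\sigma}+(1-\delta)^{1+\sigma}\le\delta+(1-\delta)=1$.

b) Separation means that $f(p)\le a<f(q)-t$ or that $f(q)-t\le a<f(p)-2t$. These half-open intervals have lengths $(f(q)-f(p)-t)^+$ and $(f(p)-f(q)-t)^+$.
\end{proof}

Let $\lambda$ be the product of the counting measure on the coordinate tests and the Lebesgue measure on $[0,\infty)$. For $t>0$ define
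\begin{align*}
A_t&=\{(f,a):f\text{ is a coordinate test and }(f,a,t)\text{ is admissible}\},\\
I_t&=\int_{A_t}\tau_f(a+2t)\,\lambda(d(f,a)).
\end{align*}
Note that $\lambda(A_t)<\infty$. A node with $|Q|=1$ is a leaf and stores its point. At any other node we apply the first applicable rule from the following list, and we continue with the children using fresh randomness.
\begin{itemize}
\item[(R1)] If $(f_k,a,T_k(y))$ is admissible for some $k\in[d]$ and $a\ge0$, use such a cut.
\item[(R2)] If $I_t>\frac3\varepsilon S_y(t)$ for some $t\in\{y_1,\dots,y_d\}$, fix such a $t$. Draw $(f,a)$ from $\lambda$, restricted to $A_t$ and normalized, and use the cut $(f,a,t)$.
\item[(R3)] Let $Q^\circ$ consist of $\lceil|Q|/2\rceil$ points of $Q$ which are closest to $z$ in the norm $\|\cdot\|$. Store one point of $Q^\circ$ at the node. The only child is $Q\setminus Q^\circ$, and every query is sent there.
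\end{itemize}
A query follows its path from the root to a leaf. The points stored along this path are its \emph{candidates}.

\begin{proposition}\label{prop:cost}
For every outcome of the random choices, the tree is built in time and space $n^{1+\sigma}(d\log n)^{O(1)}$, and the candidates of a query are found in time $(d\log n)^{O(1)}$.
\end{proposition}

\begin{proof}
Every child has at most $(1-\gamma)|Q|$ points, so the depth is at most $12d\ln n$. By Lemma \ref{lem:cut} a), the sum of $|Q|^{1+\sigma}$ over the nodes of any one depth is at most $n^{1+\sigma}$. Hence the sum of $|Q|$ over all nodes is $O(n^{1+\sigma}d\log n)$.

At a node we evaluate the $3d$ tests on $Q$ and sort the values of each test. For given $f$ and $t$, the pair $(\tau_f(a),\tau_f(a+2t))$ is constant on each of at most $2|Q|+1$ intervals which partition $[0,\infty)$. So we can check (R1), compute the numbers $I_t$, sample from $A_t$ and carry out (R3) in time $|Q|(d\log n)^{O(1)}$. A node keeps $O(d)$ numbers, and a test is evaluated in time $O(d\log d)$.
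\end{proof}

\section{Inner Problem: Approximation Guarantee}\label{sec:guarantee}

The main task is to show that (R3) is only applied when half of the points are close to the center. We define
\begin{equation}\label{eq:constants}
r=\left\lceil\frac{\log(2\log m)}{\log(1+\sigma)}\right\rceil,\qquad K=\frac{3}{\varepsilon(1-2^{-\sigma})},\qquad R=96(9r+4K).
\end{equation}
These constants appear only in the analysis. Since $m\ge4$, we have $(1+\sigma)^r\ge2\log m\ge4$. It follows that
\begin{equation}\label{eq:r}
2^{1-(1+\sigma)^r}\le\frac1m\qquad\text{and}\qquad2^{-(1+\sigma)^{rh}}\le m^{-2h}\quad\text{for all integers }h\ge1,
\end{equation}
where the second inequality uses $x^h\ge hx$ for $x\ge2$.

Fix a node with $|Q|\ge2$ at which neither (R1) nor (R2) applies. Call $p\in Q$ \emph{regular} if $\tau_f(a)>0$ for every test $f$ and every $a\ge0$ with $f(p)>a$. For a fixed test, the points violating this condition form a union of nested subsets of $Q$, each of which contains a fraction less than $\gamma$ of the points. So at most a fraction $3d\gamma=1/4$ of the points is not regular.

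Until the end of the proof of Proposition \ref{prop:ball}, let $p$ be uniformly distributed on $Q$. Put $U=p-z$ if $p$ is regular and $U=0$ otherwise. By the definition of $\tau_f$,
\begin{equation}\label{eq:regular}
\P\big(p\text{ is regular and }f(p)>a\big)\le\tau_f(a)
\end{equation}
for all tests $f$ and all $a\ge0$. We first exploit the failure of (R2).

\begin{lemma}\label{lem:mean}
There is a non-negative decreasing vector $v\in\R^d$ such that $\E[T_k(U)]\le T_k(v)$ for all $k\in[d]$ and $\|v\|\le2(2r+K)\|y\|$.
\end{lemma}

\begin{proof}
\emph{Step 1: Definition of $v$.} For $a\ge0$ and integers $k\ge0$ let
\[
\bar S(a)=\sum_f\int_a^\infty\tau_f(s)\,ds,\qquad\bar T_k=\inf_{a\ge0}\{ka+\bar S(a)\},
\]
where the sum runs over the coordinate tests. By \eqref{eq:regular} we have $\E[S_U(a)]\le\bar S(a)$. Proposition \ref{prop:rep} a) gives
\[
\E[T_k(U)]=\E\Big[\inf_{a\ge0}\{ka+S_U(a)\}\Big]\le\inf_{a\ge0}\big\{ka+\E[S_U(a)]\big\}\le\bar T_k .
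\]
As an infimum of increasing affine functions, $k\mapsto\bar T_k$ is increasing and concave. We have $\bar T_0=0$ because $\bar S$ vanishes eventually. We have $\bar T_k=\bar S(0)$ for $k\ge d$ because $\sum_f\tau_f\le d$. Hence $v_k=\bar T_k-\bar T_{k-1}$, $k\in[d]$, defines a non-negative decreasing vector with $T_k(v)=\bar T_k$ for all $k\ge0$.

\emph{Step 2: A recursion for $\bar S$.} Fix $k\in[d]$ and $t=y_k$. For a coordinate test $f$, let $\pi_f(s)=\tau_f(s+2t)$ if $(f,s)\in A_t$ and $\pi_f(s)=0$ otherwise. Fix $s\ge0$ and consider the cuts $(f,s+2jt,t)$ for $j=0,\dots,r-1$. If none of them is admissible, then \eqref{eq:decay}, $\tau_f\le1/2$ and \eqref{eq:r} imply
\[
\tau_f(s+2rt)\le\tau_f(s)^{(1+\sigma)^r}\le\frac{\tau_f(s)}m .
\]
Otherwise, let $j$ be the last admissible index and $l=r-1-j$. Since $(1+\sigma)^l\ge1+\sigma l$, we get from \eqref{eq:decay} that
\[
\tau_f(s+2rt)\le\pi_f(s+2jt)^{(1+\sigma)^l}\le2^{-\sigma l}\,\pi_f(s+2jt).
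\]
In both cases,
\[
\tau_f(s+2rt)\le\frac{\tau_f(s)}m+\sum_{j=0}^{r-1}2^{-\sigma(r-1-j)}\pi_f(s+2jt).
\]
We integrate over $s\ge a$ and sum over $f$. Since $\sum_f\int_0^\infty\pi_f(s)\,ds=I_t$ and (R2) does not apply, this yields
\begin{equation}\label{eq:recursion}
\bar S(a+2rt)\le\frac{\bar S(a)}m+\frac{I_t}{1-2^{-\sigma}}\le\frac{\bar S(a)}m+KS_y(t),\qquad a\ge0 .
\end{equation}

\emph{Step 3: The norm of $v$.} Use $a+2rt$ in the infimum which defines $\bar T_k$. By \eqref{eq:recursion},
\[
\bar T_k\le\frac{mka+\bar S(a)}m+2r\,kt+KS_y(t).
\]
We minimize over $a$ and recall from Proposition \ref{prop:rep} a) that $T_k(y)=kt+S_y(t)$. This gives
\begin{equation}\label{eq:self}
T_k(v)\le\frac1mT_{mk}(v)+(2r+K)T_k(y),\qquad k\in[d].
\end{equation}
Put $v_i=0$ for $i>d$. Define $v^{(\ell)}=(v_{(j-1)m+\ell})_{j\in[d]}$ for $\ell=1,\dots,m$ and $v'=\frac1m\sum_\ell v^{(\ell)}$. Then $v'$ is non-negative and decreasing, and $T_k(v')=T_{mk}(v)/m$. Thus \eqref{eq:self} says that $v\preceq v'+(2r+K)y$. Up to a permutation, $v^{(\ell)}$ is the restriction of $v$ to a residue class modulo $m$. So $\|v'\|\le\|v\|/2$ by Lemma \ref{lem:parts} a). Now \eqref{eq:fan} gives $\|v\|\le\|v\|/2+(2r+K)\|y\|$, which is the assertion.
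\end{proof}

The failure of (R1) turns these bounds for expectations into tail bounds.

\begin{proposition}\label{prop:ball}
If $|Q|\ge2$ and neither \textup{(R1)} nor \textup{(R2)} applies, then at least half of the points of $Q$ have distance at most $R\|y\|$ from the center.
\end{proposition}

\begin{proof}
Let $v$ be as in Lemma \ref{lem:mean} and let $k\in[d]$. At least half of the points satisfy $T_k(p-z)\ge b_k$, and at most a quarter of all points is not regular. Hence $b_k\le4\E[T_k(U)]\le4T_k(v)$.

No cut $(f_k,a,T_k(y))$ is admissible. Starting from $\tau_{f_k}(0)\le1/2$ and applying \eqref{eq:decay} $rh$ times, we obtain with \eqref{eq:r}
\[
\tau_{f_k}\big(2rh\,T_k(y)\big)\le2^{-(1+\sigma)^{rh}}\le m^{-2h},\qquad h=1,2,\dots
\]
The profile $w=4v+2ry$ satisfies $h\,T_k(w)\ge b_k+2rh\,T_k(y)$. If $T_k(U)>h\,T_k(w)$, then $p$ is therefore regular and $f_k(p)>2rh\,T_k(y)$. By \eqref{eq:regular}, this event has probability at most $m^{-2h}$.

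Lemma \ref{lem:tails} now gives $\E\|U\|\le12\|w\|$, and Lemma \ref{lem:mean} gives $\|w\|\le(18r+8K)\|y\|$. By Markov's inequality, $\P(\|U\|>R\|y\|)\le1/4$. As $U=p-z$ with probability at least $3/4$, the claim follows.
\end{proof}

\begin{theorem}\label{thm:inner}
Let $q\in\R^d$ and suppose that $q-p\preceq y$ for some $p\in P$. With probability at least $n^{-\varepsilon}$, some candidate $p'$ of $q$ satisfies $\|q-p'\|\le(2R+1)\|y\|$.
\end{theorem}

\begin{proof}
We show by induction on $N=|Q|$ that a tree built on a set $Q\ni p$ provides such a candidate with probability at least $N^{-\varepsilon}$. Note that $\|q-p\|\le\|y\|$ by \eqref{eq:fan}. This settles the case $N=1$. For $N\ge2$ we distinguish the three rules.

Under (R1) we have $|f_k(q)-f_k(p)|\le T_k(q-p)\le T_k(y)$. By Lemma \ref{lem:cut}, the query is sent to a smaller set which contains $p$, and the induction hypothesis applies.

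Under (R3) the induction hypothesis applies if $p\notin Q^\circ$. If $p\in Q^\circ$, then both $p$ and the stored point $p'$ lie within distance $R\|y\|$ of $z$ by Proposition \ref{prop:ball}. Hence $\|q-p'\|\le(2R+1)\|y\|$.

Under (R2) let $L\subseteq A_t$ be the set of pairs $(f,a)$ whose cut separates $q$ from $p$. Every coordinate belongs to two tests. So Lemma \ref{lem:cut} b) and Proposition \ref{prop:rep} b) give
\[
\lambda(L)\le2S_{q-p}(t)\le2S_y(t).
\]
Write $\delta=\tau_f(a+2t)$. For $(f,a)\in A_t\setminus L$, the query is sent to a set which contains $p$ and has at most $(1-\delta)N$ points. The conditional probability of success is then at least
\[
N^{-\varepsilon}(1-\delta)^{-\varepsilon}\ge N^{-\varepsilon}(1+\varepsilon\delta).
\]
Since $1+\varepsilon\delta\le3/2$, the total probability of success is at least
\[
\frac{N^{-\varepsilon}}{\lambda(A_t)}\int_{A_t\setminus L}(1+\varepsilon\delta)\,d\lambda
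\ge\frac{N^{-\varepsilon}}{\lambda(A_t)}\Big(\lambda(A_t)+\varepsilon I_t-3S_y(t)\Big)\ge N^{-\varepsilon}.
\]
The last inequality is the condition in (R2).
\end{proof}

\section{Outer Problem: Finite Approximation}\label{sec:outer}

It remains to replace the infimum in \eqref{eq:outer} by a minimum over few profiles. Let $\ell=\lceil\log d\rceil$. We denote by $\Y$ the set of profiles which take values in $\{1,2^{-1},\dots,2^{-\ell}\}$ and are constant on each block $\{2^j,\dots,2^{j+1}-1\}\cap[d]$, $j\ge0$. This restricts the function $k\mapsto T_k(y)$ to be piecewise linear on a fixed grid, in analogy to the approximation of the outer problem in \citet{BG20}. Similar roundings and counting arguments occur in \citet{ANNRW17} and \citet{CS19}.

\begin{lemma}\label{lem:net}
We have $|\Y|\le4d^2$. For every symmetric norm with $\|e_1\|=1$ and every $x$ with $\|x\|\le1$ there is a $y\in\Y$ with $x\preceq y$ and $\|y\|\le5$.
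\end{lemma}

\begin{proof}
There are $\ell+1$ values and at most $\ell+1$ blocks. Hence $|\Y|\le\binom{2\ell+1}{\ell}\le4^\ell\le4d^2$.

From $\|e_1\|=1$ we get $x_1^*\le1$. On the block starting at $2^j$, let $y$ be equal to the least permitted value which is at least $x^*_{2^j}$. Then $y\in\Y$ and $y\ge x^*$ coordinatewise. An index $i$ in this block satisfies $\lceil i/2\rceil\le2^j$, so
\[
y_i\le2x^*_{\lceil i/2\rceil}+2^{-\ell}.
\]
Splitting into odd and even indices shows that the vector $(x^*_{\lceil i/2\rceil})_{i\in[d]}$ has norm at most $2\|x\|$. The constant vector with entries $2^{-\ell}$ has norm at most $d2^{-\ell}\le1$. Thus $\|y\|\le5$.
\end{proof}

We arrive at the main result.

\begin{theorem}\label{thm:main}
Let $\|\cdot\|$ be a symmetric norm on $\R^d$ with cube dimension $\mu\le d$, and let $\sigma>0$ and $\varepsilon\in(0,1]$. The near neighbor problem for $n$ points can be solved with factor
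\[
\kappa=O\left(\frac{\log\log(4\mu)}{\log(1+\sigma)}+\frac1{\varepsilon\min\{\sigma,1\}}\right),
\]
space and preprocessing time $n^{1+\sigma+\varepsilon}(d\log n)^{O(1)}$ and query time $n^{\varepsilon}(d\log n)^{O(1)}$. The constant in the bound for $\kappa$ is absolute, and the algorithm does not need to know $\mu$.
\end{theorem}

\begin{proof}
We may assume that $\|e_1\|=1$. For every $y\in\Y$ we build $\lceil2n^\varepsilon\rceil$ independent trees. A query collects its candidates from all trees and returns the closest one. The bounds on time and space follow from Proposition \ref{prop:cost} and Lemma \ref{lem:net}.

Suppose that $\|q-p\|\le1$ for some $p\in P$. By Lemma \ref{lem:net} there is a $y\in\Y$ with $q-p\preceq y$ and $\|y\|\le5$. By Theorem \ref{thm:inner}, the probability that no tree for this profile provides a candidate within distance $5(2R+1)$ is at most $(1-n^{-\varepsilon})^{2n^\varepsilon}\le e^{-2}<1/3$. So we can take $\kappa=5(2R+1)$. The stated order follows from \eqref{eq:constants} and $1-2^{-\sigma}\ge\min\{\sigma,1\}/2$.
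\end{proof}

Taking $\varepsilon/2$ for both parameters gives the bound announced in the introduction.

\begin{corollary}\label{cor:main}
For every $\varepsilon\in(0,1]$ and every symmetric norm on $\R^d$, the near neighbor problem can be solved with factor $O(\varepsilon^{-1}\log\log(4d)+\varepsilon^{-2})$, space and preprocessing time $n^{1+\varepsilon}(d\log n)^{O(1)}$ and query time $n^\varepsilon(d\log n)^{O(1)}$.
\end{corollary}

\begin{remark}
For fixed $\sigma$ we may even choose $\varepsilon=1/\log\log(4d)$ in Theorem \ref{thm:main} and keep the factor $O(\log\log(4d))$. For fixed $\sigma$ and $\varepsilon$, Example \ref{ex:cube} gives the factor $O(\log(2p))$ for $\ell_p$, the factor $O(\log\log(4\Lambda))$ for Orlicz norms with doubling constant $\Lambda$, and the factor $O(\log\log(4\phi(1)))$ for the norm of a spectral risk measure with spectrum $\phi$. None of these depends on $d$.
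\end{remark}

The dependence on $\mu$ is the same as in Indyk's bound for $\ell_\infty^\mu$, and every symmetric norm contains this special case.

\begin{proposition}\label{prop:converse}
A data structure with factor $\kappa$ for a symmetric norm with cube dimension $\mu$ yields a data structure with factor $4\kappa$ for $\ell_\infty^\mu$. The only additional work is the application of a fixed linear map to the data and to the query.
\end{proposition}

\begin{proof}
Take $v_1,\dots,v_\mu$ from the definition of $\mu$, scaled such that their sum has norm $1$. Since the supports are disjoint, $\frac14\|a\|_\infty\le\|\sum_\ell a_\ell v_\ell\|\le\|a\|_\infty$ for all $a\in\R^\mu$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} is optimal in this relative sense. The lower bounds of \citet{ACP08} and \citet{KP12} for $\ell_\infty$ hold in restricted models of computation, and we do not claim a lower bound for unrestricted data structures. Note also that Indyk's structure for $\ell_\infty$ is deterministic with query time $(d\log n)^{O(1)}$. Ours is randomized and has the additional factor $n^\varepsilon$, like the one in \citet{ANNRW17}.
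\end{remark}

\section{Choosing the Norm at Query Time}\label{sec:universal}

Suppose that the data points are vectors of losses in $d$ equally likely scenarios and that different users measure deviations with different spectral risk measures. Then the norm is not known when the data are preprocessed. The set $\Y$ does not depend on the norm, and the trees use it only in (R3). This last dependence can be removed if we are content with $d$ in place of $\mu$.

\begin{theorem}\label{thm:universal}
Let $\sigma>0$ and $\varepsilon\in(0,1]$, and let $R_d$ be the constant $R$ from \eqref{eq:constants} for $m=4d$. There is a data structure with the time and space bounds of Theorem \ref{thm:main} which is built without reference to a norm and returns a list of data points for each query. For every fixed query $q$, the following holds with probability at least $2/3$ simultaneously for all symmetric norms with $\|e_1\|=1$: if $\min_{p\in P}\|q-p\|\le1$, then the list contains a point $p'$ with $\|q-p'\|\le5(2R_d+1)$.
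\end{theorem}

\begin{proof}
For $y\in\Y$ consider the symmetric norm
\[
\|x\|_y=\max_{k\in[d]}\frac{T_k(x)}{T_k(y)} .
\]
It satisfies $\|y\|_y=1$, and $\|x\|_y\le c$ is equivalent to $x\preceq cy$ for $c\ge0$. For each $y\in\Y$ we build $\lceil n^\varepsilon\ln(12d^2)\rceil$ independent trees with profile $y$ and norm $\|\cdot\|_y$. The list consists of all candidates.

Call $y\in\Y$ feasible if $q-p\preceq y$ for some $p\in P$. The cube dimension of $\|\cdot\|_y$ is at most $d$, and $R$ is increasing in $m$. For a feasible $y$, Theorem \ref{thm:inner} therefore shows that the list contains a point $p_y$ with
\[
q-p_y\preceq(2R_d+1)\,y,
\]
except with probability at most $1/(12d^2)$. Since $|\Y|\le4d^2$, this holds for all feasible $y$ at once with probability at least $2/3$.

Assume this event, and take any symmetric norm with $\|e_1\|=1$ and $\min_{p\in P}\|q-p\|\le1$. Lemma \ref{lem:net} provides a feasible $y$ with $\|y\|\le5$. By \eqref{eq:fan} we conclude that $\|q-p_y\|\le5(2R_d+1)$.
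\end{proof}

For fixed $\sigma$ and $\varepsilon$ the factor is again $O(\log\log(4d))$. A user only has to evaluate his or her own norm on the $n^\varepsilon(d\log n)^{O(1)}$ points of the list. A range of radii is covered by one rescaled copy of the structure for each power of two in that range, at the price of a factor $2$ in the approximation.

\end{document}
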